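\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bC}{\mathbf{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
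\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Mesoscopic Fluctuations for Random Quantum Expanders of Fixed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fluctuations of smooth linear eigenvalue statistics on all scales $\eta\geq N^{-2+\eps}$ in the bulk of Hastings' random quantum expander, which is built from a fixed number of $N\times N$ Haar unitaries and has eigenvalue spacing $N^{-2}$. The topological expansion of the fluctuation moments is shown to remain valid to every order, with $(N^2\eta)^{-1}$ as the small parameter. This includes the scales below $N^{-1}$, which lie outside the stable range of the Weingarten calculus. The leading term is explicit and describes a crossover from non-Gaussian macroscopic fluctuations to a mesoscopic central limit theorem with the variance of the Gaussian orthogonal ensemble.
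\end{abstract}

\section{Introduction}

In 1963, Dyson and Mehta~\cite{DM} found that a smooth linear statistic of the eigenvalues of a large random matrix has a variance of order one, no matter how many eigenvalues contribute to it. Their formula has since been turned into a central limit theorem (CLT) on mesoscopic scales, i.e., on scales between the eigenvalue spacing and the width of the spectrum. This was done for the Gaussian orthogonal ensemble (GOE) in~\cite{BK}, for Wigner matrices in~\cite{HK}, and for matrices with correlated entries in~\cite{EL}. In these models, a matrix of size $D$ is built from about $D^2$ random variables. Less is known when their number is only about $D$. For random regular graphs of fixed degree, optimal rigidity~\cite{HMY} and GOE statistics in the bulk~\cite{OAI,HHW} have been established, while the mesoscopic CLT of~\cite{Lee} concerns scales above $1/\log D$.

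\medskip
The quantum counterpart of a random regular graph was introduced by Hastings~\cite{Has}. Fix an even degree $d\geq4$, let $U_1,\dots,U_{d/2}$ be independent Haar unitaries of size $N$, and consider
\begin{equation}\label{eq-model}
H:\ x\longmapsto\sum_{i=1}^{d/2}\big(U_ixU_i^*+U_i^*xU_i\big)
\end{equation}
on the space of traceless Hermitian matrices. This is a real symmetric operator of size $D=N^2-1$, and $H/d$ is the nontrivial part of a quantum channel. It is also the Hecke operator of $d/2$ random group elements in the adjoint representation, and hence a large-rank analog of the operators for which Gamburd, Jakobson, and Sarnak~\cite{GJS} observed random matrix statistics numerically. Hastings proved that $\|H\|\to2\sqrt{d-1}$ in probability. This has been extended to strong convergence in a large class of representations~\cite{BC,MdlS,CGvH}. The eigenvalue density of $H$ tends to the Kesten--McKay density $\varrho$; for macroscopic results on related tensor models, see~\cite{LOY,FM}.

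\medskip
We are interested in the fluctuations around this limit, i.e., in
\begin{equation}\label{eq-defX}
X(f):=\Tr f(H)-D\int f(x)\varrho(x)\dx x.
\end{equation}
For polynomials $f_1,\dots,f_k$, the Weingarten calculus expands the joint moment of the $X(f_j)$ in powers of $N^{-2}$. The leading coefficient is given by second-order freeness~\cite{MSS,Rad}, and the others by sums over surfaces~\cite{MP}. The polynomial method of Chen, Garza-Vargas, Tropp, and van Handel~\cite{CGTvH} transfers expansions of this kind to smooth functions (see~\cite{MdlS,CGvH}, and~\cite{CN} for products of traces). However, the underlying rational formulas require polynomials of degree $\cO(N)$, and so does the Schwinger--Dyson series of~\cite{Has}. Such polynomials resolve the spectrum only on the scale $N^{-1}$, and a window of this width still contains about $N$ eigenvalues of $H$.

\medskip
In the present paper, we show that the expansion nevertheless remains correct almost down to the eigenvalue spacing. More precisely, if $f_1,\dots,f_k$ vary on a scale $\eta\geq N^{-2+\eps}$ in the bulk, then for every order $m$ and every $\delta>0$,
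\begin{equation}\label{eq-intro}
\E\prod_{j=1}^kX(f_j)=\sum_{g=0}^{m-1}\frac{\m_g[f_1,\dots,f_k]}{N^{2g}}+\cO\Big(\frac{N^\delta}{(N^2\eta)^m}\Big),
\end{equation}
where the $\m_g$ are the coefficients obtained for polynomials, extended by continuity. The leading term is the joint moment of explicit weighted sums of independent exponential variables. These sums are non-Gaussian for $\eta\sim1$ and become Gaussian as $\eta\to0$. We thus obtain the mesoscopic CLT with the GOE variance for every fixed degree and on all scales $N^{-2+\eps}\leq\eta\ll1$. We are not aware of an earlier mesoscopic CLT for~\eqref{eq-model}. The case $m=0$ of~\eqref{eq-intro} yields optimal rigidity in the bulk.

\medskip
The proof compares the Laplacian on the unitary group with that on the much larger orthogonal group of the representation space. Their difference is a four-valent tensor, and integration by parts leads to a recursion for diagrams built from this tensor and from resolvents. We show that a few operator norms control all diagrams with a gain of a power of $N$ per vertex. The recursion can therefore be stopped after boundedly many steps. This gives only crude bounds, but it also shows that a fluctuation moment, viewed as a function of the dimension, is very close to a Laurent polynomial of \emph{bounded} degree. Its coefficients can be read off in much larger dimensions, where the Weingarten calculus applies.

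Several tools are taken from earlier work. Besides the polynomial method, we use Szegedy's product of two reflections~\cite{Sze} and the method of characteristics for resolvents~\cite{HL,vSW}. Reducing products of resolvents to divided differences within a recursion for moments is familiar from Wigner matrices~\cite{CES,Rek}. The control of a diagram by the norm of a rearranged covariance is in the spirit of~\cite{BBvH}, and reading a graph sum as a product of operators is the approach of~\cite{MS}.

\medskip
The paper is organized as follows. After fixing the notation, we collect the facts on traces of words that define the coefficients $\m_g$ (Section~\ref{sect-words}) and set up the resolvent calculus (Section~\ref{sect-reflections}). Section~\ref{sect-results} contains the expansion (Theorem~\ref{thm-main}), the formula for its leading term (Theorem~\ref{thm-leading}), and the applications (Corollaries~\ref{cor-CLT} and~\ref{cor-rigidity}). The proofs are given in Sections~\ref{sect-mainproof} and~\ref{sect-restproof}. The estimates on almost macroscopic scales are deferred to the appendix.

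\subsection{General Notation}
We write $A\lesssim B$ if $A\leq CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Constants may depend on $d$ and on all parameters that are declared fixed. The operator, Hilbert--Schmidt, and trace norms are $\|\cdot\|$, $\|\cdot\|_2$, and $\|\cdot\|_1$, all unnormalized. The transpose is $A^t$, and $\tr=N^{-1}\Tr$ on $N\times N$ matrices.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\cO(N^{-C})$ for every $C$. We write $A\prec B$ or $A=\cO_\prec(B)$ if $|A|\leq N^\delta B$ w.o.p.\ for every $\delta>0$, uniformly in all parameters that are not fixed. The quantities built from resolvents below are bounded by a power of $N$, and so are their Lipschitz constants. Hence such bounds pass to expectations and, by a grid argument, hold simultaneously for all spectral parameters.

Set $q:=d-1$. We use $w$ for reduced words in the free group on $d/2$ generators, $|w|$ for their length, $e$ for the empty word, and $s$ for the $d$ letters (generators and their inverses). Substituting the Haar unitaries into $w$ gives $U_w$. With $\pi(w)x:=U_wxU_w^*$, we have $H=\sum_s\pi(s)$. Real vector spaces are complexified when needed. If $\pi$ is replaced by the regular representation, then $H$ has the spectral density
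\[
\varrho(x)=\frac{d\sqrt{4q-x^2}}{2\pi(d^2-x^2)},\qquad|x|\leq2\sqrt q,
\]
and its resolvent is
\begin{equation}\label{eq-tree}
(z-H)^{-1}=\frac u{1-u^2}\sum_wu^{|w|}\pi(w),\qquad z=\frac1u+qu,\quad|u|<q^{-1/2}.
\end{equation}
Throughout the paper, we fix a compact interval $I\subset(-2\sqrt q,2\sqrt q)$ and set $r_z(x):=(x-z)^{-1}$.

\begin{definition}[Scale of a test function]
A smooth function $f$ has \emph{scale $\eta\in(0,1]$} if it is supported in $I$ and $\|f^{(j)}\|_{L^1}\leq C_j\eta^{1-j}$ for all $j\geq0$, where the constants $C_j$ are fixed.
\end{definition}

\subsection{Preliminaries Part 1: Traces of Words}\label{sect-words}
Let $\cP$ be a set of cyclically reduced words that represents, up to conjugation and inversion, each nontrivial element that is not a proper power exactly once.

\begin{theorem}[\cite{MSS,Rad} and {\cite[Sect.~1]{MP}}]\label{thm-words}
As $N\to\infty$, the variables $j^{-1/2}\Tr U_w^j$ with $w\in\cP$ and $j\geq1$ converge in joint $*$-moments to independent standard complex Gaussians $\vartheta_{w,j}$. Moreover, the expectation of a product of an even number of traces $\Tr U_w$ is, for large $N$, an even rational function of $N$.
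\end{theorem}

A \emph{trace polynomial of degree at most $T$} is a linear combination, with coefficients independent of the dimension $N$, of terms $N^{-j}\prod_i\tr U_{w_i}$ with $j\geq0$ and $j+\sum_i|w_i|\leq T$. The following crude form of the polynomial method~\cite{CGTvH,MdlS} is sufficient for us.

\begin{lemma}\label{lem-poly}
Let $Z$ be a trace polynomial of degree at most $T$ such that $|Z|\leq M$ for all $N$ and all unitaries. Then $\E Z=\psi(1/N)$ for $N\geq CT^8$, where $\psi$ is analytic and bounded by $CM$ on the disk $|x|\leq(CT^8)^{-1}$, and $C$ is a universal constant.
\end{lemma}

\begin{proof}
By the Weingarten formula and the character expansion of the Weingarten function~\cite{CS}, $\E Z=\psi(1/N)$ for $N>T$, where $\psi$ is a linear combination of terms $x^j\prod_{i=1}^l(1+c_ix)^{-1}$ with $|j|\leq3T$, $l\leq T$, and integers $|c_i|\leq T$. Hence
\[
p(x):=\psi(x)\prod_{c=1}^T(1-c^2x^2)^T
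\]
is a Laurent polynomial with $|p(1/N)|\leq M$ for $N>T$. It is therefore a polynomial, of degree at most $l_0:=5T^2$. Put $x_0:=(4l_0^2)^{-1}$. Every point of $[0,x_0]$ is within $x_0^2$ of some $1/N\in[0,x_0]$, and Markov's inequality gives $\sup|p'|\leq2l_0^2x_0^{-1}\sup|p|$ on this interval. Thus $\sup|p|\leq2M$ there, and $|p^{(j)}(0)|\leq2M(8l_0^4)^j$. It follows that $|p|\leq6M$ on the disk $|x|\leq(8l_0^4)^{-1}$, on which the product over $c$ has modulus at least $1/2$.
\end{proof}

The lemma is uniform in the coefficients. We may thus apply it to coefficients that depend on $N$, by freezing them and letting the dimension vary.

\begin{corollary}\label{cor-poly}
Let $Y$ be a $d\times d$ matrix of operators on $\C^{N\times N}$. Assume that its entries are linear combinations, with coefficients independent of the dimension, of maps $x\mapsto(\prod_i\tr U_{w_i})U_wxU_{w'}$ of total word length at most $T$, each having some $w_i\neq e$. If $\|Y\|\leq M$ for all $N$ and all unitaries, then $\|Y\|\prec MT^8/N$.
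\end{corollary}

\begin{proof}
The normalized trace $Z$ of $(YY^*)^p$ is a trace polynomial. By Theorem~\ref{thm-words} and H\"older's inequality, the corresponding $\psi$ vanishes to order $2p$ at zero. The Schwarz lemma gives $\E\|Y\|^{2p}\leq dN^2\E Z\leq C_pN^2(MT^8/N)^{2p}$ for every $p$.
\end{proof}

For a polynomial $f$, expand $f(H)=\sum_w\widehat f(w)\pi(w)$ in the group algebra. As $\widehat f(e)=\int f\varrho$, we have
\begin{equation}\label{eq-Xwords}
X(f)=\sum_{w\neq e}\widehat f(w)\big(|\Tr U_w|^2-1\big).
\end{equation}
By Theorem~\ref{thm-words}, the joint moments of these variables are bounded even rational functions of $N$ for large $N$.

\begin{definition}[Expansion coefficients]\label{def-m}
For polynomials $f_1,\dots,f_k$, the numbers $\m_g[f_1,\dots,f_k]$ are defined by
$\E\prod_jX(f_j)=\sum_{g\geq0}N^{-2g}\m_g[f_1,\dots,f_k]$ for large $N$.
\end{definition}

Applying Lemma~\ref{lem-poly} to $N^{-2k}\prod_jX(f_j)$ shows that
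\begin{equation}\label{eq-mbound}
|\m_g[f_1,\dots,f_k]|\lesssim T^{16(k+g)}\prod_j\sup_{[-d,d]}|f_j|
\end{equation}
if all degrees are at most $T$. By expansion in Chebyshev polynomials, $\m_g$ therefore extends to a multilinear form on $C^\infty([-d,d])$ that is continuous in some $C^l$-norm.

\subsection{Preliminaries Part 2: Two Reflections}\label{sect-reflections}
Consider the space of tuples $(x_s)_s$ of traceless Hermitian matrices indexed by the letters. It has dimension $n:=dD$, and we write $\langle\cdot\rangle:=n^{-1}\Tr$ for operators on it. Define two orthogonal reflections and their product by
\[
(Px)_s:=\frac2d\sum_{s'}x_{s'}-x_s,\qquad(Qx)_s:=\pi(s)x_{s^{-1}},\qquad W:=PQ.
\]
Note that $\langle Q\rangle=0$ and $\langle P\rangle=a:=2/d-1$. For $|\zeta|<1$, let
\[
G=G(\zeta):=(1-\zeta W)^{-1},\qquad\text{so that}\quad G^t=PGP=(1-\zeta W^{-1})^{-1}.
\]
With $z:=d(\zeta+\zeta^{-1})/2$, the Woodbury formula applied to $1-\zeta W=(1+\zeta Q)-\zeta(P+1)Q$ gives the blocks and the trace of $G$:
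\begin{align}
(1-\zeta^2)G_{ss'}&=(1-\zeta Q)_{ss'}+(1-\zeta\pi(s))(z-H)^{-1}(\pi(s')^{-1}-\zeta),\label{eq-blocks}\\
2\langle G\rangle-1&=-a\frac{1+\zeta^2}{1-\zeta^2}+\frac{\zeta^{-1}-\zeta}D\Tr(z-H)^{-1}.\label{eq-traceG}
\end{align}
Let $\tau$ denote the analog of $\langle\cdot\rangle$ in the regular representation. From~\eqref{eq-tree} and~\eqref{eq-traceG}, we get
\begin{equation}\label{eq-h}
h(\zeta):=2\tau(G)-1=\Big(1+\frac{4a^2\zeta^2}{(1-\zeta^2)^2}\Big)^{1/2},\qquad\langle G\rangle-\tau(G)=\frac{\zeta-\zeta^{-1}}{2D}X(r_z).
\end{equation}
Further, $W^jP$ is conjugate to $P$ for even $j$ and to $Q$ for odd $j$. Hence
\begin{equation}\label{eq-GP}
\langle GP\rangle=\tau(GP)=\frac a{1-\zeta^2}.
\end{equation}

Let $\Omega$ be the set of $\zeta=e^{-y+\ri\theta}$ with $0<y\leq2$ and $d\cos\theta\in I'$, where $I'\subset(-2\sqrt q,2\sqrt q)$ is a compact neighborhood of $I$. We call $y$ the \emph{height} of $\zeta$ and write $\Omega(\eta)$ for the points of height at least $\eta$. We have $\Re h>0$ in the unit disk, and $h(e^{\ri\theta})^2=1-a^2/\sin^2\theta>0$ for $d\cos\theta\in I'$. Thus $|h|+|h'|\lesssim1$ and $\Re h\sim1$ on $\Omega$. In particular, the height grows with speed $\sim1$ along the \emph{characteristics} $\dot\zeta=-h(\zeta)\zeta$. Our arguments move spectral parameters by $o(1)$, and they do so boundedly many times. Each time, we shrink $I'$ and the upper bound for $y$ by an arbitrarily small fixed amount, without changing the notation.

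A \emph{label} at $\zeta$ is one of $G,G^t,GP,PG,1,P$. The set of labels is closed under transposition, complex conjugation (with $\zeta$ replaced by $\overline\zeta$), and multiplication by $P$. Moreover,
\begin{equation}\label{eq-products}
G(\zeta_1)G(\zeta_2)=\frac{\zeta_1G(\zeta_1)-\zeta_2G(\zeta_2)}{\zeta_1-\zeta_2},\qquad G(\zeta_1)G(\zeta_2)^t=\frac{G(\zeta_1)+G(\zeta_2)^t-1}{1-\zeta_1\zeta_2}.
\end{equation}
If $|\zeta_1-\zeta_2|$ is less than a small multiple of $\eta$, we write the divided difference as a Cauchy integral over a circle of radius $\sim\eta$. Consequently, \emph{a product of two labels in $\Omega(\eta)$ is an integral of labels in $\Omega(\eta/2)$ against an $N$-independent measure of total variation $\cO(\eta^{-1})$}.

\medskip
Next, we differentiate with respect to the unitaries. Write $U_s=V_sV_{s^{-1}}^*$ with $d$ independent Haar unitaries $V_s$. Let $(\sigma_\alpha)_{\alpha\leq n}$ be an orthonormal basis in which each $\sigma_\alpha$ is supported in a single block $s$. Let $\partial_\alpha$ be the derivative at $t=0$ along $V_s\mapsto\exp(\ri t\sigma_\alpha/\sqrt{2N})V_s$, and let $L_\alpha$ act as $\ri[\sigma_\alpha,\cdot]/\sqrt{2N}$ on this block and as zero on the others. Then $\partial_\alpha Q=[L_\alpha,Q]$. The numbers $(L_\alpha)_{ij}$ are the structure constants of a compact Lie algebra, so they are real and totally antisymmetric in $(\alpha,i,j)$. Set
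\[
\cL:=\frac12\sum_\alpha\partial_\alpha^2,\qquad\cS(F):=\sum_\alpha L_\alpha FL_\alpha^t,\qquad\cY(F):=\cS(F)-\tau(F).
\]
Invariance of the Haar measure gives $\E\cL\Phi=0$ for smooth $\Phi$. The map $\cS$ is completely positive, is symmetric for the trace pairing, and sees only the diagonal blocks of $F$. We have $\cS(1)=1$, $\cS(P)=a$, and $\cS(Q)=0$.

\begin{lemma}\label{lem-generator}
Let $F\in\{G,G^t,GP,PG\}$ be a label at $\zeta\in\Omega$. Then
\begin{equation}\label{eq-generator}
\partial_\alpha F=\sum\pm AL_\alpha C,\qquad\cL F=-h\zeta\partial_\zeta F+F^\flat+\sum\pm A\cY(B)C,
\end{equation}
where the sums are finite and $A,B,C$ are labels at $\zeta$. Here, $F^\flat$ is a linear combination of labels at $\zeta$ with bounded coefficients, and $\tau(F^\flat)=h\zeta\partial_\zeta\tau(F)$.
\end{lemma}

\begin{proof}
We have $\partial_\alpha W=PL_\alpha PW-WL_\alpha$ and $\cL W=-W$. Using $\zeta WG=G-1$ and $\cS(Q)=0$, we obtain $\partial_\alpha G=GPL_\alpha P(G-1)-(G-1)L_\alpha G$ and
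\begin{align}
\cL G={}&-GP\cS(G^t-1)P(G-1)-(G-1)\cS(G-1)G-G(G-1)\nonumber\\
&+GP\cS(PG-P)G+(G-1)\cS(GP)P(G-1).\label{eq-LG}
\end{align}
Insert $\cS=\tau+\cY$. The $\tau$-part of the first line is $-hG(G-1)=-h\zeta\partial_\zeta G$. By~\eqref{eq-GP} and~\eqref{eq-products}, that of the second line is
\[
G^\flat:=\frac{2a\zeta^2}{(1-\zeta^2)^2}(G+G^t-1)P.
\]
The other labels are obtained by multiplying with $P$. The identity for $\tau(F^\flat)$ follows by differentiating $h^2$ in~\eqref{eq-h} if $F\in\{G,G^t\}$, and by differentiating~\eqref{eq-GP} otherwise.
\end{proof}

\section{Main Results}\label{sect-results}

\subsection{Expansion of the Fluctuation Moments}
Recall that the even degree $d\geq4$ and the interval $I$ are fixed, and that $X(f)$ and $\m_g$ were introduced in~\eqref{eq-defX} and Definition~\ref{def-m}.

\begin{theorem}[Topological expansion on all mesoscopic scales]\label{thm-main}
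Fix $k\geq1$, $m\geq0$, and $\eps,\delta>0$. Let $N^{-2+\eps}\leq\eta\leq1$, and let $f_1,\dots,f_k$ have scale $\eta$. Then
\[
\E\prod_{j=1}^kX(f_j)=\sum_{g=0}^{m-1}\frac{\m_g[f_1,\dots,f_k]}{N^{2g}}+\cO\Big(\frac{N^\delta}{(N^2\eta)^m}\Big),
\]
uniformly in $\eta$ and in the test functions.
\end{theorem}

\subsection{The Leading Term and Applications}
For smooth $f$, let $c_l(f):=\pi^{-1}\int_0^\pi f(2\sqrt q\cos\theta)\cos(l\theta)\dx\theta$. With the Gaussians of Theorem~\ref{thm-words}, define
\begin{equation}\label{eq-xi}
\xi(f):=\sum_{w\in\cP}\sum_{j\geq1}\frac{2|w|\,c_{j|w|}(f)}{q^{j|w|/2}}\big(j|\vartheta_{w,j}|^2-1\big).
\end{equation}

\begin{theorem}\label{thm-leading}
For smooth test functions, the series~\eqref{eq-xi} converges in every $L^p$, and $\m_0[f_1,\dots,f_k]=\E\prod_j\xi(f_j)$. If $f$ is real and has scale $\eta$, then
\[
\E\xi(f)=\cO(\eta),\qquad\mathrm{Var}\,\xi(f)=2\sum_{l\geq1}l\,c_l(f)^2+\cO(\eta^2),
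\]
and the cumulant of order $p\geq3$ of $\xi(f)$ is $\cO(\eta^p)$.
\end{theorem}

The exponential variables $|\vartheta_{w,j}|^2$ play the role that Poisson cycle counts play for regular graphs~\cite{DJPP,Lee}. For a fixed real $f\neq0$ supported in $I$, the fourth cumulant of $\xi(f)$ is positive by~\eqref{eq-cumulants} below, so the macroscopic fluctuations are not Gaussian. On smaller scales, the dependence on $d$ disappears.

\begin{corollary}[Mesoscopic CLT]\label{cor-CLT}
Fix $E\in(-2\sqrt q,2\sqrt q)$, $\eps>0$, and a real $\varphi\in C_c^\infty(\R)$. If $\eta\to0$ and $\eta\geq N^{-2+\eps}$, then $X(\varphi((\cdot-E)/\eta))$ converges, in distribution and in moments, to a centered Gaussian with variance
\[
\frac1{2\pi^2}\iint\Big(\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^2\dx x\,\dx y.
\]
\end{corollary}

\begin{corollary}[Rigidity]\label{cor-rigidity}
Let $\lambda_1\leq\dots\leq\lambda_D$ be the eigenvalues of $H$, and define $x_i$ by $\int_{-2\sqrt q}^{x_i}\varrho=i/D$. Then $|\lambda_i-x_i|\prec N^{-2}$ uniformly for $x_i\in I$.
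\end{corollary}

\section{Proof of Theorem~\ref{thm-main} (Topological Expansion)}\label{sect-mainproof}
Throughout this section, $K:=n\eta$, where $\eta$ is the scale under consideration. Up to a constant, this is the expected number of eigenvalues in a window of width $\eta$.

\subsection{Part 1: Diagrams}
Define the deterministic tensor
\begin{equation}\label{eq-Delta}
\Delta_{ijkl}:=\sum_\alpha(L_\alpha)_{ij}(L_\alpha)_{kl}-\frac{\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}}n.
\end{equation}
The subtracted term is the analog of the first one for the full orthogonal group $O(n)$. Contracting $\Delta$ with $F_{jl}$ gives
\[
\cS^\circ(F):=\cS(F)-\langle F\rangle+F^t/n.
\]
The tensor $\Delta$ is antisymmetric in $(i,j)$ and in $(k,l)$, and it is symmetric under the exchange of these pairs. The Jacobi identity gives $\Delta_{ijkl}=\Delta_{ikjl}-\Delta_{iljk}$. Hence contracting \emph{any} two indices of $\Delta$ with $F$ gives one of $\pm\cS^\circ(F)$, $\pm\cS^\circ(F^t)$, $\pm\cS^\circ(F-F^t)$.

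\begin{definition}[Diagrams]
A \emph{diagram} $\Gamma$ is a finite four-regular multigraph, possibly with loops, together with finitely many vertex-free \emph{circles}. Each vertex carries $\Delta$, with its four indices assigned to the four half-edges. Each edge is oriented and carries a label, and each circle carries a label $G(\zeta)$. For a connected component $\Gamma_0$ with $v_0\geq1$ vertices, let $\val(\Gamma_0)$ be the full contraction and set
\[
x_\eta(\Gamma_0):=K^{-1}\eta^{v_0}\val(\Gamma_0).
\]
For a circle, set $x_\eta:=\langle G\rangle-\tau(G)$. We extend $x_\eta$ multiplicatively over components. The \emph{size} $|\Gamma|$ is the number of vertices plus the number of components, including circles.
\end{definition}

Note that $|x_\eta(\Gamma)|$ is nondecreasing in $\eta$ when $\Gamma$ is kept fixed. To estimate diagrams, we use positive operators that dominate the labels. Let $\Theta(\zeta):=G+G^*-1=(1-|\zeta|^2)GG^*$. A \emph{weight of scale $\eta\leq1/2$} is a sum $R$ of a fixed number of operators
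\[
\int_\eta^1\big(\Theta(e^{-y+\ri\theta})+\Theta(e^{-y-\ri\theta})\big)\frac{\dx y}y,\qquad d\cos\theta\in I'.
\]
At an eigenvalue $e^{\ri\phi}$ of $W$, this integral is comparable to $(\eta+\min_\pm|e^{\ri\phi}-e^{\pm\ri\theta}|)^{-1}$. We record the consequences. A weight is real symmetric, commutes with $P$ and $W$, and satisfies $1\lesssim R\lesssim\eta^{-1}$. It is an integral of labels with total variation $\cO(\log\eta^{-1})$. Dividing the scale by $M\geq1$ increases $R$ by a factor $\cO(M)$ at most. Finally, $\|R^{-1/2}FR^{-1/2}\|\lesssim1$ for every label $F$ in $\Omega(\eta)$ whose angle occurs in $R$. Given a weight, we put
\[
\cT(Z):=\eta R^{1/2}\cS^\circ(R^{1/2}ZR^{1/2})R^{1/2}.
\]

\begin{definition}[A priori bounds]\label{def-C}
We say that $\bC(\eta,\rho)$ holds if all labels $F,F'$ in $\Omega(\eta)$ and all weights $R$ of scale $\eta$ satisfy
\begin{itemize}
\item[(a)] $\sup_{\|Z\|_2=1}\|\cT(Z)\|_2\prec\rho$,
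\item[(b)] $\eta\|R^{1/2}\cS^\circ(F)R^{1/2}\|\prec\rho$,
\item[(c)] $|\langle F\rangle-\tau(F)|+|\langle F'\cS^\circ(F)\rangle|\prec\rho$,
\item[(d)] $\|\cY(F)\|\leq C_*$ w.o.p., for a constant $C_*$.
\end{itemize}
\end{definition}

By~(d), we have $\langle R\rangle\leq\|\cS(R)\|\prec1$. By~(a) and the symmetries of $\Delta$, all matrices $Z$ simultaneously satisfy
\begin{equation}\label{eq-Gram}
\eta\sum_\alpha|\Tr(L_\alpha R^{1/2}ZR^{1/2})|^2\prec(\rho+K^{-1})\|Z\|_2^2.
\end{equation}

\begin{lemma}\label{lem-graph}
Assume $\bC(\eta,\rho)$ with $\rho=N^{-\gamma}\geq K^{-1}$. There is $c>0$, depending only on $\gamma$, such that $x_\eta(\Gamma)\prec N^{-c|\Gamma|}$ for all diagrams of fixed size with labels in $\Omega(\eta)$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is connected. Circles and diagrams with one vertex are covered by~(c), so let $\Gamma$ have $v\geq2$ vertices. Choose a weight $R$ containing the angles of all labels. Replace each label $F$ by the bounded matrix $R^{-1/2}FR^{-1/2}$, and each $\Delta$ by $\widehat\Delta:=\eta(R^{1/2})^{\otimes4}\Delta$. The contraction then equals $Kx_\eta(\Gamma)$.

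\medskip
\underline{\smash{Bounds for one vertex:}} As an operator from two of its indices to the other two, $\widehat\Delta$ has norm $\prec\rho$ by~(a). Now contract one index with a unit vector $x$. By the dual form of~\eqref{eq-Gram}, the first term of~\eqref{eq-Delta} gives a tensor of squared norm
\[
\prec\rho\eta\sum_\alpha\|R^{1/2}L_\alpha R^{1/2}x\|^2\leq\rho\eta\|\cS(R)\|\,\|R^{1/2}x\|^2.
\]
The second term gives $\cO(\eta^2\|Rx\|^2\|R\|_2^2/n^2)\prec K^{-1}\eta\|R^{1/2}x\|^2$, since $\|R\|_2^2\prec n/\eta$. Thus $\widehat\Delta$ has operator norm $\prec\rho^{1/2}$ for every splitting of its indices into two nonempty sets. Summing over a basis of vectors $x$ gives $\|\widehat\Delta\|_2^2\prec\rho K$. Finally, complete positivity gives $\|\cS(R^{1/2}ZR^{1/2})\|\leq\|\cS(R)\|\|Z\|$, and hence
\begin{equation}\label{eq-Tbounds}
\|\cT(Z)\|\prec\|Z\|,\qquad\|\cT(Z)\|_1\prec K\|Z\|.
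\end{equation}

\underline{\smash{Decomposition into blocks:}} Subdivide the edges to make the graph simple, and consider its blocks, i.e., its maximal two-connected subgraphs. All degrees are even, so there are no bridges, and each cut vertex has two half-edges in each of exactly two blocks. Call the other four-valent vertices \emph{inner}. A block is either a cycle or has at least two inner vertices. Root the tree of blocks at a block that is not a loop of $\Gamma$.

For a non-root block $B$, let $Z_B$ be the matrix obtained by contracting $B$ and its descendants, leaving open the two indices at the cut vertex that leads to the parent. This vertex inserts one of $\pm\cT(Z_B)$, $\pm\cT(Z_B^t)$, $\pm\cT(Z_B-Z_B^t)$ into the parent. If $B$ has $k_B$ inner vertices, then
\begin{equation}\label{eq-block}
\|Z_B\|\prec\rho^{k_B/2}\prod_{B'\text{ child of }B}\|\text{matrix inserted by }B'\|.
\end{equation}
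To see this, we use that the vertices of a two-connected graph can be ordered so that the endpoints of a given edge come first and last, and every other vertex has both an earlier and a later neighbor~\cite{LEC}. Split the cut vertex into the two endpoints of such an edge. Processing the remaining vertices in order writes $Z_B$ as a product of operators. Each factor is the tensor at one vertex, acting from a nonempty set of its indices to the nonempty complement, tensored with an identity. This proves~\eqref{eq-block}.

The full contraction obeys the bound~\eqref{eq-block} for the root, with an additional factor $K$. If the root has inner vertices, we use the same ordering between two inner vertices joined by a path of two-valent ones, and we estimate these two by $\|\widehat\Delta\|_2^2\prec\rho K$. If the root is a cycle, we estimate one inserted matrix in trace norm by~\eqref{eq-Tbounds}. In this case, its norm is replaced by $\|Z_{B'}\|$.

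\medskip
\underline{\smash{Counting the gains:}} By~\eqref{eq-Tbounds}, no cut vertex causes a loss. Every inner vertex gains $\rho^{1/2}$. Every loop of $\Gamma$ gains $\rho$ by~(b), except possibly the one estimated in trace norm. Let $i$ be the number of inner vertices plus the number of loops. The choice of the root ensures $i\geq2$, so these factors multiply to at most $\rho^{i/4}$.

Call a non-root cycle with exactly one child a \emph{link}. Along a maximal chain of $l$ links, we may instead apply~(a) $l$ times and use $\|Z\|\leq\|Z\|_2\leq\sqrt n\|Z\|$ at the two ends. With $l_0:=\lceil1/\gamma\rceil$, the chain thus gains $\rho^{(l-l_0)_+}$. At most $i$ blocks are loops or have inner vertices. These include all leaves, so at most $i$ blocks have two or more children. Hence at most $2i$ non-root blocks are not links, and there are at most $2i$ maximal chains. As cut vertices correspond to non-root blocks,
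\[
v\leq(3+2l_0)i+\sum_{\text{chains}}(l-l_0)_+.
\]
Therefore $x_\eta(\Gamma)\prec\rho^{v/(12+8l_0)}$, and $|\Gamma|\leq2v$ completes the proof.
\end{proof}

\subsection{Part 2: The Recursion}
We regard the spectral parameters $\zeta_i$ of the non-constant labels of a diagram as independent variables.

\begin{lemma}\label{lem-step}
Let $\Gamma$ have fixed size and labels in $\Omega(\eta)$. There is a complex measure $\mu$ on diagrams of size at most $|\Gamma|+1$ with labels in $\Omega(\eta/8)$ such that
\[
\sum_ih(\zeta_i)\zeta_i\partial_{\zeta_i}\E x_\eta(\Gamma)=\frac1\eta\int\E x_\eta(\Gamma')\mu(\dx\Gamma'),\qquad\int\kappa^{|\Gamma'|}|\mu|(\dx\Gamma')\lesssim\kappa^{|\Gamma|+1}
\]
for all $\kappa\in[\max(\eta,K^{-1/2}),1]$. The measure $\mu$ is a polynomial in $K^{-1}$ whose coefficients are bounded measures that do not depend on $N$.
\end{lemma}

\begin{proof}
Expand $0=\E\cL x_\eta(\Gamma)$ using the Leibniz rule and Lemma~\ref{lem-generator}. The terms $-h\zeta\partial_\zeta$ give the left-hand side. In the other terms, we split $\sum_\alpha L_\alpha\otimes L_\alpha$ into $\Delta$ and the Kronecker deltas of~\eqref{eq-Delta}. When both derivatives fall on one label, this reads
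\begin{equation}\label{eq-Ysplit}
\cY(B)=\cS^\circ(B)+(\langle B\rangle-\tau(B))-B^t/n.
\end{equation}
Adjacent labels are multiplied out by~\eqref{eq-products}, at a cost of $\eta^{-1}$ per product. Every normalized trace $\langle F\rangle$ is written as the bounded number $\tau(F)$ plus a circle; by~\eqref{eq-GP}, the circle is absent unless $F\in\{G,G^t\}$. We say that a term has \emph{type $(\beta,j)$} if its coefficient is $\cO(\beta/\eta)$ and $|\Gamma'|=|\Gamma|+j$. There are four cases.

\begin{itemize}
\item[(i)] \emph{Both derivatives fall on one edge.} The term $F^\flat$ has type $(\eta,0)$. The first term of~\eqref{eq-Ysplit} adds a vertex, and the second adds a circle and requires one product. Both have type $(1,1)$. The third requires two products and has type $(K^{-1},0)$.

\item[(ii)] \emph{Both fall on one circle.} The term $\langle G^\flat\rangle=\tau(G^\flat)$ is used up by the derivative of the centering $\tau(G)$. The first term of~\eqref{eq-Ysplit} turns the circle into a component with one vertex after one product, and has type $(1,1)$. By~\eqref{eq-LG}, the second gives $-2(\langle G\rangle-\tau(G))\langle G(G-1)\rangle$. Since $\tau(G(G-1))=\zeta h'/2$ is bounded, this splits into the types $(\eta,0)$ and $(1,1)$. The third term has the types $(K^{-1},0)$ and $(K^{-1},-1)$.

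\item[(iii)] \emph{They fall on two different edges.} Inserting $\Delta$ has type $(1,1)$ if the edges lie in the same component, and type $(K^{-1},0)$ otherwise. The Kronecker deltas reconnect the two edges, which costs $n^{-1}\eta^{-2}$. If the number of components changes by $j\in\{-1,0,1\}$, the normalization contributes $K^j$. The type is $(K^{j-1},j)$.

\item[(iv)] \emph{They fall on a circle and on another edge or circle.} Inserting $\Delta$ merges two components and adds a vertex. It costs $n^{-1}\eta^{-2}$, so it has type $(K^{-1},0)$. The Kronecker deltas cost $n^{-2}\eta^{-3}$ and have type $(K^{-2},-1)$ or $(K^{-2},-2)$.
\end{itemize}
In each case, $\beta\kappa^j\leq\kappa$.
\end{proof}

Let $\eta\leq\eta_0=o(1)$. Starting from a diagram with labels in $\Omega(\eta)$, move all spectral parameters along the characteristics from time $0$ to time $\eta_0$. At time $t$, all heights are $\gtrsim\eta+t$, and Lemma~\ref{lem-step} on this scale computes the time derivative of the expectation. Each new diagram is treated in the same way, from the time of its creation to time $\eta_0$. Raising the scale in $x_\eta$ costs nothing, and lowering it by a constant factor costs a constant. After a fixed number $J$ of iterations, we arrive at
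\begin{equation}\label{eq-iterated}
\E x_\eta(\Gamma)=\int\E x_{c_J\eta_0}(\Gamma')\nu(\dx\Gamma')+\int_0^{\eta_0}\!\!\int\E x_{c_J(\eta+t)}(\Gamma')\nu_t(\dx\Gamma')\frac{\dx t}{\eta+t}
\end{equation}
with a constant $c_J\in(0,1/2]$. The diagrams have bounded size, and their labels lie in $\Omega(c_J\eta_0)$ and $\Omega(c_J(\eta+t))$, respectively. For all $\kappa\in[\max(\eta_0,K^{-1/2}),1]$,
\begin{equation}\label{eq-masses}
\int\kappa^{|\Gamma'|}|\nu|(\dx\Gamma')\lesssim|\log\eta|^J\kappa^{|\Gamma|},\qquad\int\kappa^{|\Gamma'|}|\nu_t|(\dx\Gamma')\lesssim|\log\eta|^J\kappa^{|\Gamma|+J}.
\end{equation}
Moreover, $\nu$ is a polynomial of bounded degree in $1/n$. Its coefficients depend on $\eta$ and $\eta_0$ but not on the dimension, and their total variations are bounded by a power of $\eta^{-1}$.

\begin{lemma}\label{lem-remainder}
Fix $\gamma,C>0$. Assume that $\max(\eta_0,K^{-1/2})\leq N^{-\gamma}$ and that $\bC(\eta',N^{-\gamma})$ holds for $\eta'\in[\eta/\log N,\eta_0]$. Then the second term of~\eqref{eq-iterated} is $\cO(N^{-C})$ if $J=J(\gamma,C)$ is large enough.
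\end{lemma}

\begin{proof}
Combine Lemma~\ref{lem-graph} with~\eqref{eq-masses} for $\kappa=N^{-\min(c,\gamma)}$. Recall that $c$ does not depend on the size of the diagram, and hence not on $J$.
\end{proof}

\subsection{Part 3: Induction on the Scale}
The starting point of the induction is proved in Appendix~\ref{app-initial}.

\begin{lemma}\label{lem-initial}
The bounds $\bC(\eta,\eta^{1/4})$ hold for $N^{-1/30}\leq\eta\leq1/2$.
\end{lemma}

\begin{lemma}\label{lem-apriori}
For every $\eps>0$, there is $\gamma>0$ such that $\bC(\eta,N^{-\gamma})$ holds for $N^{-2+\eps}\leq\eta\leq N^{-\eps}$.
\end{lemma}

\begin{proof}
We may assume $\eps\leq1/90$. Put $\eta_0:=N^{-\eps}$. By Lemmas~\ref{lem-initial} and~\ref{lem-graph}, there is $\gamma\in(0,\eps/4]$ such that, with $\rho:=N^{-\gamma}$,
\begin{equation}\label{eq-top}
x_{c\eta_0}(\Gamma)\prec\rho^{|\Gamma|}
\end{equation}
for every fixed $c\in(0,1]$ and all diagrams of fixed size with labels in $\Omega(c\eta_0)$. Assume that $\bC(\eta,\rho)$ holds on $[\eta_1,\eta_0]$, where $N^{-2+\eps}\leq\eta_1\leq\eta_0^3$. For $\eta_1=\eta_0^3$, this is Lemma~\ref{lem-initial}. We extend the range to $[\eta_1M^{-1/2},\eta_0]$, where $M=N^\omega$ and $\omega\in(0,\gamma/12]$ does not depend on $\eta_1$. Boundedly many such extensions prove the lemma. Note that $K^{-1/2}\leq\rho$ on all scales that occur.

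\medskip
\underline{\smash{Step 1: Comparison of two scales.}} For $\eta\in[\eta_1/M,\eta_0]$, comparing the weights of different scales gives~(a) and~\eqref{eq-Gram} with $M\rho$ in place of $\rho$, as well as $\|\cS(R)\|\prec M$. The bounds (b)--(d) require an argument. Let $\zeta$ have height in $[\eta_1/M,\eta_1]$, and let $\zeta(t)$ be the characteristic starting from it. Choose $t^+\sim\eta_1$ such that $\zeta(t^+)\in\Omega(\eta_1)$. For a label $F$ at $\zeta$, let $F^+$ be the same label at $\zeta(t^+)$. We claim that
\begin{equation}\label{eq-compare}
\|\cY(F)-\cY(F^+)\|\prec\rho^{1/3}.
\end{equation}

Let the $V_s$ follow the stationary diffusion with generator $\cL$ up to a time $t_*$, which is a small constant multiple of $\eta_0$. By a grid argument, all known bounds hold simultaneously for $t\leq t_*$. At time $t$, we evaluate $F$ at $\zeta(t_*-t)$, whose height we call $y_t$, and $F^+$ at $\zeta(t_*-t+t^+)$. It\^o's formula and Lemma~\ref{lem-generator} give
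\begin{equation}\label{eq-Ito}
\dx\cY(F)=\sum_\alpha\cS(\partial_\alpha F)\dx\mathsf B_\alpha+\Big(\cY(F^\flat)+\sum\pm\cS(A\cY(B)C)\Big)\dx t
\end{equation}
with independent Brownian motions $\mathsf B_\alpha$, and likewise for $F^+$. Let $z_t$ be the maximum of $\|\cY(F)-\cY(F^+)\|$ over the four non-constant labels, and stop when $z_t=1$. Initially, $z_0\lesssim\eta_1/\eta_0^2\leq\rho$. Below, $R$ is a weight of scale $y_t$ containing the angles of $F$ and $F^+$.

We first bound the martingale. Let $x$ be a unit vector and $(e_j)$ the standard basis. We have $x^*\cS(AL_\alpha C)e_j=\Tr(L_\alpha C\cS(e_jx^*)A)$, so~\eqref{eq-Gram} yields
\begin{align*}
\sum_{\alpha,j}|x^*\cS(AL_\alpha C)e_j|^2&\prec\frac{M\rho}{y_t}\sum_j\|R^{1/2}\cS(e_jx^*)R^{1/2}\|_2^2\\
&=\frac{M\rho}{y_t}\sum_{\beta,\beta'}\Tr(L_{\beta'}^tRL_\beta)\,(L_\beta x)^*RL_{\beta'}x\leq\frac{M\rho}{y_t}\|\cS(R)\|^2.
\end{align*}
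Here we used $\Tr(L_{\beta'}^tRL_\beta)=\cS(R)_{\beta'\beta}$, which follows from total antisymmetry. The same bound holds for the adjoints. Let $\mathsf M_t=\sum_\alpha\int_0^t\mathsf M_\alpha\dx\mathsf B_\alpha$ be the Hermitian dilation of the martingale in~\eqref{eq-Ito}. We have shown that $\mathsf v_t:=\int_0^t\|\sum_\alpha\mathsf M_\alpha^2\|\prec M^3\rho$. By It\^o's formula, $\Tr\exp(\lambda\mathsf M_t-\lambda^2\mathsf v_t/2)$ is a supermartingale for real $\lambda$ (cf.~\cite{Tro}). Hence $\sup_t\|\mathsf M_t\|\prec(M^3\rho)^{1/2}$.

We turn to the drift. Before the stopping time, (d) for $F^+$ gives $\|\cY(F)\|\leq C_*+1$. Thus $\cY(F^\flat)$ contributes $\cO(\eta_0)$. If $B$ is a label of height at least $\max(y_t,\eta_1)$, then (b), (c), and~\eqref{eq-Ysplit} give
\begin{equation}\label{eq-drift}
\|\cS(A\cY(B)C)\|\lesssim\|\cS(R)\|\,\|R^{1/2}\cY(B)R^{1/2}\|\prec M\rho/y_t.
\end{equation}
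This covers the equation for $F^+$ at all times, and that for $F$ as long as $y_t\geq\eta_1$. When $y_t<\eta_1$, write $\cY(B)=\cY(B^+)+Z$ with $\|Z\|\leq z_t$. The first part is again covered by~\eqref{eq-drift}. For the second, the Cauchy--Schwarz inequality and $GG^*=\Theta/(1-|\zeta|^2)$ give
\[
\|\cS(AZC)\|\leq z_t\|\cS(AA^*)\|^{1/2}\|\cS(C^*C)\|^{1/2}\lesssim z_t/y_t,
\]
with a constant that depends only on $C_*$ and $\Omega$. The integral of $1/y_t$ over the times with $y_t<\eta_1$ is $\cO(\log M)$. Gr\"onwall's inequality therefore yields $z_t\prec M^{C_0}\rho^{1/2}$ for a constant $C_0$. We choose $\omega$ so small that $M^{C_0}\leq\rho^{-1/6}$. Then w.o.p.\ the process is not stopped, and~\eqref{eq-compare} follows by stationarity.

Taking the trace in~\eqref{eq-compare} gives $\langle F\rangle-\tau(F)\prec\rho^{1/3}$, and then $\|\cS^\circ(F-F^+)\|\prec\rho^{1/3}$ by~\eqref{eq-Ysplit}. This proves~(b) with $\rho^{1/3}$. Since $\langle F'\cS^\circ(F)\rangle$ is symmetric in $F,F'$ and $\langle R\rangle\prec M$, we may replace both labels in~(c) at a cost of $M\rho^{1/3}$. Finally, $C_*$ increases only by $o(1)$, so the same $\omega$ works in every extension. Altogether, $\bC(\eta,\rho^{1/4})$ holds on $[\eta_1/M,\eta_0]$.

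\medskip
\underline{\smash{Step 2: Recovery of the exponent.}} Let $\eta\in[\eta_1M^{-1/2},\eta_1]$. By Step~1 and Lemma~\ref{lem-remainder}, the second term of~\eqref{eq-iterated} is negligible for large $J$. The first is bounded by~\eqref{eq-top} and~\eqref{eq-masses} with $\kappa=\rho$. Hence
\[
\E x_\eta(\Gamma)\prec\rho^{|\Gamma|}
\]
for all diagrams of fixed size with labels in $\Omega(\eta)$. Let $Y$ be either the map $\cT$ or the matrix $\eta R^{1/2}\cS^\circ(F)R^{1/2}$. Expanding the weights into labels shows that $\Tr(YY^*)^p$ is $K$ times an integral of $x_\eta(\Gamma)$ over connected diagrams with $2p$ vertices, with polylogarithmic total variation. So $\E\|Y\|^{2p}\prec K\rho^{2p}$ for every $p$, which gives (a) and~(b). The $2p$-th absolute powers of the quantities in~(c) are diagrams with $2p$ components, which gives~(c). Part~(d) was shown in Step~1.
\end{proof}

\subsection{Part 4: Conclusion}
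We now let the dimension vary. This turns the small exponent in Lemma~\ref{lem-apriori} into the sharp one.

\begin{lemma}\label{lem-resolvents}
Fix $k,m,\eps,\delta$ as in Theorem~\ref{thm-main} and a small $c_0>0$. If $\eta\geq N^{-2+\eps}$, $\Re z_j\in I$, and $\eta\leq|\Im z_j|\leq c_0$, then
\[
\E\prod_{j=1}^kX(r_{z_j})=\sum_{g=0}^{m-1}\frac{\m_g[r_{z_1},\dots,r_{z_k}]}{N^{2g}}+\cO\Big(\frac{N^\delta}{\eta^k(N^2\eta)^m}\Big).
\]
\end{lemma}

\begin{proof}
We may assume $\delta<\eps/4$, and it suffices to obtain $N^{2(k+m)\delta}$ in place of $N^\delta$. Keep $N$ and the $z_j$ fixed, and set
\[
j_0:=2k+2m,\qquad C_1:=25j_0,\qquad N_0:=\lceil N^\delta\eta^{-1/2}\rceil,\qquad N_1:=N^{C_1+2}.
\]
Then $N^\delta\leq N_0\leq N$. For a dimension $N'\in[N_0,2N_1]$, put $y:=N_0/N'$ and let $\phi(N')$ be the expectation of $\prod_j(N'^{-2}X(r_{z_j}))$ in dimension $N'$.

\medskip
\underline{\smash{Approximation with bounded degree:}} By~\eqref{eq-h}, $\phi(N')$ equals $(1-N'^{-2})^k\E x_\eta(\Gamma)$ up to a bounded factor independent of $N'$, where $\Gamma$ consists of $k$ circles. Apply~\eqref{eq-iterated} in dimension $N'$, with the initial scale $\eta N^{-\delta}$ and with $\eta_0:=N^{-\delta/20}$. Since $N'^2\eta N^{-\delta}\geq N^\delta$ and $\log N'\sim\log N$, Lemmas~\ref{lem-apriori} and~\ref{lem-remainder} apply with exponents that are uniform in $N'$. They show that $|\phi(N')|\lesssim1$ and that the second term of~\eqref{eq-iterated} is $\cO(N_1^{-j_0})$ for some fixed $J$.

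In the first term, truncate the series $G=\sum_l\zeta^lW^l$ in every label at $T:=\lceil\eta_0^{-1}\log^2N\rceil$. The error is smaller than any power of $N$. Both terms of $\Delta$ are sums of products of traces of the four matrices on which $\Delta$ is evaluated. Within one block, $\sum_\alpha\sigma_\alpha\otimes\sigma_\alpha$ is the flip minus $1/N'$. So each diagram becomes a finite sum of terms $n^{-i}N'^lZ$ with bounded $i,l$, where $Z$ is a trace polynomial of degree $\cO(T)$. Taking $l$ large enough, we have $|Z|\leq N^C$ for all dimensions and all unitaries. Lemma~\ref{lem-poly} and the form of $\nu$ now give
\[
\phi(N')=N'^l\psi(1/N')+\cO(N_1^{-j_0}),
\]
where $\psi$ is analytic and bounded by a power of $N$ on $|x|\leq N^{-\delta/2}$. As $1/N'\leq N^{-\delta}$, a Taylor polynomial of fixed order approximates $\psi$ to the required precision. Thus there is a Laurent polynomial $p(y)=\sum_jp_jy^j$, with exponents bounded independently of $N$, such that
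\begin{equation}\label{eq-Laurent}
\phi(N')=p(y)+\cO(N_1^{-j_0}),\qquad N_0\leq N'\leq2N_1.
\end{equation}

\underline{\smash{Identification of the coefficients:}} We use the following consequence of Lagrange interpolation. If a Laurent polynomial in $y$ with bounded exponents is $\cO(\beta)$ at the points corresponding to $N'\in[L,2L]$, and $L$ is large, then each of its monomials is $\cO(\beta)$ at $y=N_0/L$. Taking $L=N_0$ gives
\begin{equation}\label{eq-pj}
|p_j|\lesssim1\quad\text{for all }j.
\end{equation}
Next, write
\[
\sum_{g=0}^{m-1}N'^{-2k-2g}\m_g[r_{z_1},\dots,r_{z_k}]=\sum_{j<j_0}t_jy^j,
\]
with $t_j=0$ for all exponents that do not occur. Truncate the Chebyshev series of the $r_{z_j}$ on $[-d,d]$ at degree $N^3$. The Chebyshev coefficients decay exponentially at a rate $\gtrsim\eta$. Hence, by~\eqref{eq-mbound}, this changes $\phi$ and the $\m_g$ by less than any power of $N$. For $N'\in[N_1,2N_1]$, Lemma~\ref{lem-poly} then gives $\phi(N')=\sum_{j<j_0}t_jy^j+\cO(N^{C_1}y^{j_0})$. Comparing with~\eqref{eq-Laurent} and taking $L=N_1$, we find
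\[
|p_j-t_j|\lesssim N^{C_1}(N_0/N_1)^{j_0-j}\quad\text{for all }j<j_0,
\]
including the negative ones. At $N'=N$, this implies $|p_j-t_j|y^j\lesssim N^{C_1}(N/N_1)y^{j_0}\leq y^{j_0}$. The terms with $j\geq j_0$ are $\cO(y^{j_0})$ by~\eqref{eq-pj}. Hence $\phi(N)=\sum_{j<j_0}t_jy^j+\cO((N_0/N)^{j_0})$, and multiplying by $N^{2k}$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\chi$ be a smooth cutoff that is supported in $[-c_0,c_0]$ and equals one near zero. For $f$ of scale $\eta$ and a large fixed $p$, put $\widetilde f(x+\ri y):=\chi(y/\eta)\sum_{l\leq p}f^{(l)}(x)(\ri y)^l/l!$. The Helffer--Sj\"ostrand formula and the bounds on $f^{(l)}$ give
\[
f=\frac1\pi\int_\C\overline\partial\widetilde f(z)\,r_z\,\dx^2z,\qquad\int|\overline\partial\widetilde f(x+\ri y)|\dx x\lesssim(|y|/\eta)^p\,\mathbf 1(|y|\leq c_0\eta).
\]
Insert this for each $f_j$, both in the moment and in $\m_g$, and let $y_*:=\min_j|\Im z_j|$. On the region $y_*\leq N^{-2+\eps/2}$, we use $|X(r_z)|\leq2N^2/|\Im z|$ and $|\m_g[r_{z_1},\dots,r_{z_k}]|\lesssim y_*^{-C}$, where $C$ does not depend on $p$. Since $y_*/\eta\leq N^{-\eps/2}$, this region contributes $\cO(N^{-2m})$ for large $p$. On the complement, we apply Lemma~\ref{lem-resolvents} with $y_*$ in place of $\eta$. For $p\geq k+m$, its error term integrates to $\cO(N^\delta(N^2\eta)^{-m})$.
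\end{proof}

\section{Proof of the Formula for $\m_0$ and of the Corollaries}\label{sect-restproof}

\subsection{Proof of Theorem~\ref{thm-leading}}
Let $w\in\cP$ and $l:=j|w|$. The conjugacy class of $w^j$ contains $|w|$ words of length $l$ and $|w|(q-1)q^{i-1}$ words of length $l+2i$ for each $i\geq1$. For $f=-r_z$, the coefficients in~\eqref{eq-tree} therefore sum over this class to
\[
\frac{|w|u^{l+1}}{1-qu^2}=|w|q^{-l/2}c_l(f).
\]
Expanding at $z=\infty$ shows that the right-hand side is the sum of $\widehat f$ over the class for every polynomial $f$. The class of $w^{-j}$ is different and gives the same contribution. Hence~\eqref{eq-Xwords} and Theorem~\ref{thm-words} prove the formula for $\m_0$ on polynomials.

There are $q^l+\cO(1)$ cyclically reduced words of length $l$. So $\cP$ contains $(q^l+\cO(q^{l/2}))/(2l)$ words of length $l$, and the number of pairs $(w,j)$ with $j|w|=l$ is $n_l=q^l/(2l)+\cO(q^{l/2})$. For $p\geq2$, the joint cumulant of $\xi(f_1),\dots,\xi(f_p)$ equals
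\begin{equation}\label{eq-cumulants}
(p-1)!\sum_{l\geq1}n_l\,(2lq^{-l/2})^p\prod_{i=1}^pc_l(f_i).
\end{equation}
In the expectation, the terms with $j=1$ vanish and those with $j\geq3$ are geometrically summable. The terms with $j=2$ give
\[
\E\xi(f)=\sum_{l\geq1}c_{2l}(f)+\cO\big(\sup_l|c_l(f)|\big)=\frac{f(2\sqrt q)+f(-2\sqrt q)}4+\cO\big(\sup_l|c_l(f)|\big).
\]
These series converge absolutely and are continuous in the $C^2$-norm. This gives the convergence of~\eqref{eq-xi} in every $L^p$ and extends the formula for $\m_0$ to smooth functions. If $f$ has scale $\eta$, then $f(\pm2\sqrt q)=0$ and $|c_l(f)|\lesssim\|f\|_{L^1}\lesssim\eta$, which yields the remaining claims.\qed

\subsection{Proof of Corollaries~\ref{cor-CLT} and~\ref{cor-rigidity}}

\begin{proof}[Proof of Corollary~\ref{cor-CLT}]
Choose $I$ with $E$ in its interior. Then $f:=\varphi((\cdot-E)/\eta)$ has scale $\eta$. By Theorem~\ref{thm-main} with $m=1$ and Theorem~\ref{thm-leading}, all cumulants of $X(f)$ other than the second tend to zero. With $\Phi(\theta):=f(2\sqrt q\cos\theta)$, the variance equals, up to $o(1)$,
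\[
2\sum_{l\geq1}l\,c_l(f)^2=\frac1{4\pi^2}\int_{-\pi}^\pi\int_{-\pi}^\pi\frac{|\Phi(\theta)-\Phi(\theta')|^2}{|e^{\ri\theta}-e^{\ri\theta'}|^2}\dx\theta\,\dx\theta'.
\]
The function $\Phi$ is the sum of two bumps of width $\sim\eta$ at a distance $\sim1$, whose cross term is $\cO(\eta^2)$. After rescaling by $\eta$, each bump converges in $C^1$ to a dilation of $\varphi$, possibly reflected. The double integral in the statement is invariant under these operations, so each bump contributes half of the claimed variance.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rigidity}]
We apply Theorem~\ref{thm-main} on a slightly larger interval. The case $m=0$ gives $X(f)\prec1$ for functions of any scale in $[N^{-2+\eps},1]$. The same holds for functions on $[-d,d]$ whose derivatives of every order are bounded. Indeed, we may truncate their Chebyshev series at degree $N^\delta$. Lemma~\ref{lem-poly} and the Schwarz lemma, applied to $N^{-2k}X(f)^k$, then give $\E X(f)^k=\cO(N^{16k\delta})$.

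A step function at $E$ that is smoothed on the scale $N^{-2+\eps}$ is the sum of one such function and of $\cO(\log N)$ functions of dyadic scales. Bounding $\mathbf 1_{(-\infty,E]}$ from both sides by smoothed steps, and using that $\eps$ is arbitrary, we obtain
\[
\#\{i:\lambda_i\leq E\}-D\int_{-2\sqrt q}^E\varrho\prec1
\]
uniformly for $E$ near $I$. The claim follows because $\varrho\sim1$ there.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem-initial} (Almost Macroscopic Scales)}\label{app-initial}
We let $\pi$ act on all of $\C^{N\times N}$. The extended labels and weights obey the same norm bounds and preserve the traceless part, so it suffices to estimate the extended operators. Truncate $G=\sum_l\zeta^lW^l$ at $T:=\lceil\eta^{-1}\log^2N\rceil$. In every unitary representation, this changes the labels and weights by less than any power of $N$, and we ignore such errors. Corollary~\ref{cor-poly} will be applied with degree $\cO(T)$ and $M\lesssim\eta^{-5}$. Its error is then $\prec\eta^{-13}/N\leq N^{-1/2}$.

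Write a label as $F=\sum_wF_w\otimes\pi(w)$ with $F_w\in\C^{d\times d}$, and similarly for a weight $R$. By the symmetry between the letters, $(F_e)_{ss}=\tau(F)$. By~\eqref{eq-blocks} and~\eqref{eq-tree}, the operators $G$, $G^t$, and $R$ have the following property.
\begin{itemize}
\item[($*$)] For $|w|\geq3$, the $(s,s')$ entry of the coefficient of $w$ depends only on $|w|$, on whether $w$ starts with $s$, and on whether it ends with $s'^{-1}$.
\end{itemize}
The same formulas give
\begin{equation}\label{eq-decay}
\|F_w\|\lesssim q^{-|w|/2},\qquad\|R_w\|\lesssim q^{-|w|/2}\log N.
\end{equation}
Truncation preserves ($*$), which holds for each Taylor coefficient in $\zeta$. It also preserves~\eqref{eq-decay}, because the change in the coefficients is negligible in $\ell^2$ and each value in ($*$) is shared by $\gtrsim q^{|w|}$ words.

Using $\sum_\sigma\sigma x\sigma=\Tr x$ for an orthonormal basis of the Hermitian matrices, we find $\cS=\frac12\cE_1+\frac12\cE_2-\cR$. The three maps discard the off-diagonal blocks and send a diagonal block of the form $x\mapsto AxB$ to
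\[
x\mapsto(\tr B)Ax,\qquad x\mapsto(\tr A)xB,\qquad x\mapsto\tfrac12\big(\tr(Ax)B+\tr(xB)A\big),
\]
respectively. Thus $\cE_1$ and $\cE_2$ are the orthogonal projections onto the block-diagonal left and right multiplications. The map $N\cR$ is an average of two rearrangements of matrix entries, so $\|\cR(Z)\|_2\leq\|Z\|_2/N$.

\medskip
\underline{\smash{Proof of (b)--(d):}} Corollary~\ref{cor-poly} gives $\|\cE_j(F-\tau(F))\|\prec N^{-1/2}$. Hence
\[
\cY(F)=-\bigoplus_sY_s+\cO_\prec(N^{-1/2}),\qquad Y_s=\sum_{w\neq e}b_wp_w,\qquad p_wx:=\tr(U_w^*x)U_w,
\]
where $|b_w|\lesssim q^{-|w|/2}$ and $\|Y_s\|_2\lesssim\eta^{-1}$. It follows that $\langle F\rangle-\tau(F)\prec N^{-1/2}$ and $\langle F'\cS^\circ(F)\rangle\prec\eta^{-1}N^{-1/2}$, which proves~(c). The trace of a product of the rank-one operators $p_w$ and of operators $\pi(v)$ is a product of normalized traces of words. Collecting the terms in which all these words are trivial, Corollary~\ref{cor-poly} yields
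\begin{align*}
\Tr(Y_sY_s^*)^2&=\sum_{w\neq e}|b_w|^4+\cO_\prec(N^{-1/2}),\\
\Tr\big(R_{ss}(Y_sY_s^*)^2\big)&=\sum_{w\neq e}|b_w|^4\sum_{v:\,vw=wv}(R_v)_{ss}+\cO_\prec(N^{-1/2}).
\end{align*}
The first sum is bounded, which proves~(d). The centralizer of $w\neq e$ is cyclic and has at most two elements of each length, so the second sum is $\cO(\log N)$ by~\eqref{eq-decay}. Consequently,
\[
\|Y_s^*R_{ss}Y_s\|^2\leq\Tr(R_{ss}Y_sY_s^*)^2\leq\|R\|\Tr\big(R_{ss}(Y_sY_s^*)^2\big)\prec\eta^{-1}.
\]
Thus $\|R^{1/2}\bigoplus_sY_s\|\prec\eta^{-1/4}$. Together with $\|R\|\lesssim\eta^{-1}$ and~\eqref{eq-Ysplit}, this proves~(b).

\medskip
\underline{\smash{Proof of (a):}} The map $\cR$ and the transposition in $\cS^\circ$ contribute $\cO((N\eta)^{-1})$ to the norm of $\cT$. The maps $\cE_1$ and $\cE_2$ are treated in the same way, and we consider the first. Up to an error $\cO(N^{-2})$ from the normalization of the trace, $\cE_1-\langle\cdot\rangle$ is the orthogonal projection onto the left multiplications $B=(B_s)_s$ with $\sum_s\tr B_s=0$. Its contribution is therefore at most $\eta$ times the norm of $\Psi(B):=\cE_1(RBR)$ on this subspace, and it suffices to show that this norm is $\prec1$. Explicitly,
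\[
\Psi(B)_s=\sum_{s',w,w'}(R_w)_{ss'}(R_{w'})_{s's}\,\tr(U_{ww'}^*)\,U_wB_{s'}U_{w'}.
\]
The terms with $ww'=e$ form the map
\[
\Psi_0(B)_s=\sum_{s',w}|(R_w)_{ss'}|^2\pi(w)B_{s'}.
\]
Both $\Psi$ and $\Psi_0$ have norm $\cO(\eta^{-2})$ for all dimensions and all unitaries. Corollary~\ref{cor-poly} thus gives $\|\Psi-\Psi_0\|\prec N^{-1/2}$.

Let $A_l$ be the sum of $\pi(w)$ over $|w|=l$. Let $A_l^t$ and $A_l^{t,t'}$ be the sums in which the first letter is $t$ and, in the second case, the last letter is $t'$. (In this paragraph, a superscript $t$ is a letter.) We claim that, for some $c\in(0,1/2)$ and w.o.p.,
\begin{equation}\label{eq-mixing}
\|A_l^{t,t'}-d^{-1}q^{l-1}p_e\|\lesssim q^{(1-c)l}\quad\text{for all }l\geq1.
\end{equation}
On multiples of the identity matrix, this holds because the $d\times d$ transition matrix of reduced words has the simple eigenvalue $q$, while its other eigenvalues are $\pm1$. On traceless matrices, $\|H\|\to2\sqrt q<d$ in probability by~\cite{Has}. As $\|H\|$ is Lipschitz in the unitaries, concentration of measure on $U(N)^{d/2}$~\cite{MM} shows that $d-\|H\|\gtrsim1$ w.o.p. The identity $\sum_lu^lA_l=(1-u^2)(1-uH+qu^2)^{-1}$ then gives $\|A_l\|\lesssim q^{(1-c)l}$ on traceless matrices. This bound passes to the restricted sums through the recursions
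\[
A_l^t=\pi(t)\big(A_{l-1}-A_{l-1}^{t^{-1}}\big),\qquad A_l^{t,t'}=\big(A_{l-1}^t-A_{l-1}^{t,t'^{-1}}\big)\pi(t'),\qquad l\geq2,
\]
which proves~\eqref{eq-mixing}.

Finally, group the words in $\Psi_0$ by their length and their first and last letters. By~\eqref{eq-decay}, the words of length less than three and the errors in~\eqref{eq-mixing} contribute $\cO(\log^2N)$. By ($*$), the coefficient of $p_e$, summed over $t$ and $t'$, does not depend on $s$ and $s'$. This part of $\Psi_0$ therefore vanishes when $\sum_s\tr B_s=0$, and~(a) follows.\qed

\end{document}
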